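\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,tikz}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\setlist[enumerate]{label=(\alph*)}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\tO}{\widetilde{O}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\ind}[1]{\mathbf{1}\{#1\}}
\DeclareMathOperator{\TV}{TV}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Tr}{Tr}
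\newcommand{\ER}{Erd\H{o}s--R\'enyi}

\begin{document}
\title{Phase transitions for the dimension of\\ noisy and sparse random geometric graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study what a random geometric graph reveals about the space that generated it. The model is the noisy spherical graph $\cG(n,p,d,q)$ with $n$ vertices, edge density $p$, latent dimension $d$ and geometry strength $q$. We treat both the dense regime ($p$ constant, $q$ arbitrary) and the sparse regime ($q$ constant, $p\to0$). Let $N=nq^2p\log(2/p)$. For $d\ge n^cN$, with $c>0$ arbitrarily small, we determine up to logarithmic factors when two such graphs can be told apart from each other. This happens exactly when their expected counts of signed triangles or of signed quadrilaterals differ by more than a standard deviation.

Three phase transitions follow. Exact recovery of the dimension is lost at $d\approx N$. Beyond this point the optimal estimation error is of order $(d/N)^{3/2}$ if $q$ is known, and $(d/N)^2$ up to logarithms if it is not. At $d\approx N^2$ noise can no longer be separated from dimension: the noisy graph becomes indistinguishable from a noiseless graph of dimension $d/q^6$. At $d\asymp N^3$ geometry is lost. In the dense regime the equivalence between noise and dimension extends to other monotone connection functions.
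\end{abstract}

\section{Introduction}

Latent space models explain the edges of a network by unobserved positions of its vertices. Two questions precede any use of such a model: is there any geometry, and if so, of what dimension? For points on a high-dimensional sphere the first question has been studied intensively. Devroye, Gy\"orgy, Lugosi, and Udina~\cite{DGLU} showed that geometry disappears as the dimension grows, and Bubeck, Ding, Eldan, and R\'acz~\cite{BDER} located the transition for dense graphs at $d\asymp n^3$. The latter paper also raised the second question, and gave a first result for density $1/2$.

Liu and R\'acz~\cite{LR} added noise to the edges and asked how it interacts with the dimension. Noise and dimension both weaken the geometric signal. A third question therefore arises: can an observer tell which of the two is responsible?

Much less is known about the last two questions than about the first. A lower bound for detection compares a geometric graph with a product measure. A lower bound for the dimension must compare two geometric graphs, each of which may be far from every product measure. When $d<n$ there is not even a density for the Gram matrix to fall back on. In this paper we develop a method for such comparisons and use it to answer all three questions.

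\subsection{Random geometric graphs}

Let $x_1,\dots,x_n$ be independent and uniform on $\Sph^{d-1}$, and define $t_{p,d}$ by $\P(\ip{x_1}{x_2}\ge t_{p,d})=p$. Given the points, join each pair $i,j$ independently with probability $\phi(\ip{x_i}{x_j})$. The model $\cG(n,p,d,q)$ of~\cite{LR} uses the connection function
\[
\phi_q(u)=(1-q)p+q\ind{u\ge t_{p,d}},\qquad q\in[0,1].
\]
The case $q=1$ is the hard random geometric graph $\cG(n,p,d)$. The case $q=0$, and also the limit $d\to\infty$, is the \ER{} graph $\cG(n,p)$.

Write $a_e$ for the indicator of the edge $e$. The \emph{signed triangle count} $\tau_3$ is the sum of $\prod_e(a_e-p)$ over all triangles of the complete graph. The \emph{signed quadrilateral count} $\kappa_4$ is the same sum over all cycles of length four.

\subsection{Main results}

Fix an arbitrarily small $c\in(0,1/2)$. Throughout, $C$ denotes constants depending on $c$, and $n$ is large in terms of $c$. We put
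\[
N=nq^2p\log(2/p),\qquad \sigma_3=\frac{N^{3/2}}{\sqrt d},\qquad \sigma_4=\frac{N^2}{d}.
\]
Up to constant factors, $\sigma_3$ and $\sigma_4$ are the means of $\tau_3$ and $\kappa_4$ in units of their standard deviations under $\cG(n,p)$. We always assume that
\begin{equation}\label{eq:standing}
p\le1-c,\qquad \max\{p,q\}\ge c,\qquad N\ge c.
\end{equation}
This covers dense graphs with vanishing $q$, as well as sparse graphs with no noise or with constant noise. We call $(d,q)$ \emph{admissible} if, in addition, $d\ge n^cN$.

\begin{theorem}[Distinguishing two geometries]\label{th:main}
Let $(d,q)$ and $(d',q')$ be admissible with $d\le d'$. Let $\sigma_3',\sigma_4'$ be the quantities belonging to $(d',q')$.
\begin{enumerate}
\item (Impossibility)
\[
\TV\bigl(\cG(n,p,d,q),\cG(n,p,d',q')\bigr)\le C|\sigma_3-\sigma_3'|+(\log d')^C|\sigma_4-\sigma_4'|.
\]
If $q'\le q$, the second term may be omitted.
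\item (Possibility)
\[
\TV\bigl(\cG(n,p,d,q),\cG(n,p,d',q')\bigr)\ge1-\frac{C}{(|\sigma_3-\sigma_3'|+|\sigma_4-\sigma_4'|)^2}.
\]
\end{enumerate}
\end{theorem}

In particular, consecutive dimensions are at distance $O((N/d)^{3/2})$. This leads to optimal rates for estimating $d$. The estimators below may depend on $n$, $p$ and $c$.

\begin{theorem}[Estimating the dimension]\label{th:est}
Suppose that $N\ge n^c$ and $d\ge n^c$.
\begin{enumerate}
\item If $d=o(N^3)$, an estimator based on $\tau_3$ and $q$ has error $O_{\P}\bigl((d/N)^{3/2}+(d/N)\log^Cn\bigr)$.
\item If $d=o(N^2)$, an estimator based on $\tau_3$ and $\kappa_4$, which does not use $q$, has error $O_{\P}\bigl((d/N)^{2}+(d/N)\log^Cn\bigr)$.
\item Let $(d,q)$ be admissible. For every estimator there is $d'\in[d/2,d]$ such that, under $\cG(n,p,d',q)$, the error is at least $\min\{d,(d/N)^{3/2}\}/C$ with probability at least $1/3$. If the geometry strength may also range over $[q/2,q]$, the same holds with $\min\{d,(d/N)^2\}/(\log d)^C$.
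\end{enumerate}
\end{theorem}

Thus $d$ can be recovered exactly when $d\le N/\log^Cn$, and cannot when $d\ge n^cN$. The next result answers the third question.

\begin{theorem}[Noise looks like dimension]\label{th:noise}
Let $(d,q)$ be admissible.
\begin{enumerate}
\item $\TV\bigl(\cG(n,p,d,q),\cG(n,p,\lceil d/q^6\rceil)\bigr)\le(\log d)^C\,N^2/d$.
\item If $q\le1-c$, then $\TV\bigl(\cG(n,p,d,q),\cG(n,p,D)\bigr)\ge1-Cd^2/N^4$ for every admissible $(D,1)$.
\end{enumerate}
\end{theorem}

So for $N^2(\log d)^C\ll d\ll N^3$ the geometry is easy to detect, yet no test can decide whether the graph contains any noise. Theorem~\ref{th:gen} extends this to other connection functions.

Detection is the limiting case $d'\to\infty$ of Theorem~\ref{th:main}. For admissible $(d,q)$ it gives
\begin{equation}\label{eq:detect}
\TV\bigl(\cG(n,p,d,q),\cG(n,p)\bigr)\le C\sqrt{N^3/d}.
\end{equation}
For constant $p$, Liu and R\'acz proved that detection is possible if $d\ll n^3q^6$, and impossible if $d\gg n^3q^2$ or $nq\to0$. The bound \eqref{eq:detect} shows that $n^3q^6$ is the correct boundary. In their parametrization the results read as follows; see Figure~\ref{fg:diag}.

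\begin{corollary}[Phase diagram]\label{co:diag}
Fix $p\in(0,1)$ and $\alpha,\beta>0$. Let $d=\lceil n^\alpha\rceil$, $q=n^{-\beta}$, and $n\to\infty$.
\begin{enumerate}[label=(\Roman*)]
\item If $\alpha+2\beta<1$, then $d$ can be recovered exactly, even when $q$ is unknown.
\item If $\alpha+2\beta>1$ and $\alpha+4\beta<2$, then $d$ cannot be distinguished from $d+1$. It can be estimated within a factor $1+o(1)$, even when $q$ is unknown.
\item If $\alpha+4\beta>2$ and $\alpha+6\beta<3$, then $d$ can be estimated within a factor $1+o(1)$ when $q$ is known. The graph cannot be distinguished from $\cG(n,p,\lceil d/q^6\rceil)$.
\item If $\alpha+6\beta>3$, then the graph cannot be distinguished from $\cG(n,p)$.
\end{enumerate}
\end{corollary}

\begin{figure}[ht]
\centering
\begin{tikzpicture}[xscale=2.6,yscale=5]
\fill[green!30] (0,0)--(0,.5)--(1,0)--cycle;
\fill[cyan!25] (1,0)--(0,.5)--(2,0)--cycle;
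\fill[yellow!45] (2,0)--(0,.5)--(3,0)--cycle;
\fill[red!25] (3,0)--(0,.5)--(0,.62)--(3.5,.62)--(3.5,0)--cycle;
\foreach \x in {1,2,3} \draw (0,.5)--(\x,0) node[below] {$\x$};
\draw[->] (0,0) node[below left] {$0$}--(3.6,0) node[right] {$\alpha$};
\draw[->] (0,0)--(0,.68) node[left] {$\beta$};
\node[left] at (0,.5) {$\frac12$};
\node at (.4,.1) {I}; \node at (1.2,.1) {II};
\node at (2,.1) {III}; \node at (2.4,.4) {IV};
\end{tikzpicture}
\caption{The four phases for constant $p$. The boundaries are $d=N$, $d=N^2$ and $d=N^3$.}\label{fg:diag}
\end{figure}

\subsection{Related work}

Bubeck et al.~\cite[Theorem~5]{BDER} proved that $\cG(n,1/2,d)$ determines $d$ when $d\ll n$. A comparison of Wishart matrices by Eldan~\cite{Eldan} shows that this fails when $d\gg n$. R\'acz and Bubeck~\cite[Section~2.6]{RB} predicted the increments in $d$ of the expected signed triangle count for general $p$, and Lemma~\ref{le:mean} confirms their prediction. A Wishart comparison needs $d\ge n$ and does not see sparsity or noise. We know of no earlier lower bound for the dimension that uses either.

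Detection in the sparse hard model was studied in \cite{BBN,LMSY,DMSWX1,HMS}. Du, Mao, Sun, Wu, and Xu~\cite{DMSWX2} established the threshold $(np\log(1/p))^3$ for polynomial average degrees. The case $q=1$ of \eqref{eq:detect} is a new proof of the total variation form of their theorem; they also bound the Kullback--Leibler divergence. Mao and Wee~\cite{MW} described the critical window of the dense hard model. Soft connection functions are treated in \cite{MWX,Luo,HL}, and noisy bipartite graphs in~\cite{GPS}. The boundary $n^3q^6$ agrees with the spectral conjecture of Mao, Wu, and Xu~\cite{MWX}. In all these works one of the two hypotheses has independent edges.

Several ideas in the proof have precedents. Lemma~\ref{le:smooth} is a high-order version of an observation of Liu, Mohanty, Schramm, and Yang~\cite{LMSY}: a random cap cuts any sufficiently large subset of the sphere in nearly the expected proportion. Posterior overlaps and harmonic expansions of bounded degree are central in \cite{MWX,DMSWX2}. Luo~\cite{Luo} combines spherical integration by parts with graph expansions for polynomial kernels. The scale $N^2$ in Theorem~\ref{th:noise} parallels the scale beyond which Ch\'etelat and Wells~\cite{CW} need only a cubic correction to approximate a Wishart matrix.

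\subsection{Open problems}

Our lower bounds require $d\ge n^cN$, so they locate the threshold for exact recovery only up to a factor $n^{o(1)}$. We expect that $d\gg N$ suffices, and that the logarithm in Theorem~\ref{th:main} can be removed. We also do not treat the regime in which $p$ and $q$ both vanish, or determine the limiting constants in Theorem~\ref{th:est}.

\subsection{Outline of the paper}

Section~\ref{se:pre} fixes notation and records two formulas for integration by parts. Section~\ref{se:imp} proves Theorem~\ref{th:main}(a). Section~\ref{se:pos} analyzes the two signed counts and completes the proofs of the results above. Section~\ref{se:gen} treats other connection functions.

\section{Notations and preliminaries}\label{se:pre}

Put $\ell=\log d$ and $\nu=N/d$. For an admissible pair we have $\nu\le n^{-c}$ and $\nu\le n/d$. Together with \eqref{eq:standing} this gives
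\begin{equation}\label{eq:range}
n,\ 1/p,\ 1/q\le d^C,\qquad c/d\le\nu\le d^{-c/2}.
\end{equation}
We write $\tO(s)$ for a quantity bounded in absolute value by $C\ell^Cs$. A quantity is \emph{tame} if it is bounded by $d^C$, and \emph{negligible} if it is $O(d^{-A})$ for every $A$. Constants may also depend on fixed integers, such as the degree of a polynomial. They are uniform in all other parameters.

Let $y_{ij}=\sqrt d\,\ip{x_i}{x_j}$ and $\omega(y)=1-y^2/d$. Each $y_{ij}$ has density $\rho\propto\omega^{(d-3)/2}$ and tail function $Q(y)=\int_y^{\sqrt d}\rho$. For a function $h$ of one variable, $\E h$ means $\int h\rho$. We use the standard facts
\begin{equation}\label{eq:rho}
\P(|y_{ij}|>s)\le2e^{-s^2/2},\qquad (\omega\rho)'=-\tfrac{d-1}{d}\,y\rho .
\end{equation}

For fixed $k$, let $Y=(y_{ij})_{i,j\le k}$ with zero diagonal. Its density is proportional to $\det(I+Y/\sqrt d)^{(d-k-1)/2}$; see \cite[Chapter~5]{Muirhead}. The \emph{box} is the event that all $|y_{ij}|\le\ell$. Its complement has negligible probability. Expanding the logarithm shows that on the box the joint density equals
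\begin{equation}\label{eq:joint}
\Bigl(1+d^{-1/2}\sum_{i<j<l}y_{ij}y_{jl}y_{li}+\tO(1/d)\Bigr)\prod_{i<j}\rho(y_{ij}).
\end{equation}
Likewise $\rho=(1+\tO(1/d))\varphi$ on $[-\ell,\ell]$, where $\varphi$ is the standard normal density. Let $t$ be the standard normal upper $p$-quantile, and put $\gamma=\varphi(t)$ and $\lambda=\sqrt{\log(2/p)}$. Then
\[
|t|=O(\lambda),\qquad \gamma\asymp p\lambda,\qquad \sqrt d\,t_{p,d}=t+\tO(1/d).
\]

We measure functions by their moments. This allows very concentrated and rapidly oscillating functions.

\begin{definition}
Let $s\ge d^{-C}$. A function $h$ on $[-\sqrt d,\sqrt d]$ has \emph{size} $s$ if it is tame and $\E[hy^j]=\tO(s)$ for each fixed $j\ge0$. If $\E h=0$, we put
\[
\cS h(y)=\frac1{\omega(y)\rho(y)}\int_y^{\sqrt d}h\rho .
\]
\end{definition}

\begin{lemma}\label{le:size}
Let $h$ have size $s$. If $h'$ is tame, then $h'$ has size $s$. If $\E h=0$, then $\cS h$ has size $s$ and $\E\,\cS h=\E[hy]+\tO(s/d)$.
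\end{lemma}

\begin{proof}
By \eqref{eq:rho}, $Q\le C\omega\rho$ on $[0,\sqrt d]$. Using symmetry and $\E h=0$ for negative $y$, we get $|\cS h|\le C\sup|h|$. Integration by parts gives
\[
\E[\omega h'y^j]=\E\bigl[h\bigl(\tfrac{d-1}dy^{j+1}-j\omega y^{j-1}\bigr)\bigr],\qquad
\E[\omega\,\cS h\,y^j]=\frac{\E[hy^{j+1}]}{j+1}.
\]
To remove the factor $\omega$, insert $1=\omega\sum_{i<I}(y^2/d)^i+(y^2/d)^I$. The functions are tame, so the last summand contributes $O(s/d)$ if $I$ is a large constant.
\end{proof}

Let $\Pi_v$ be the orthogonal projection onto $x_v^\perp$, and let $\nabla_v$ be the gradient in $x_v$.

\begin{lemma}[Integration by parts]\label{le:ibp}
Let $u\ne v$, let $h$ be bounded, and let $\Phi$ be smooth in $x_v$. If $\E h=0$, then
\begin{equation}\label{eq:ibpA}
\E_{x_v}[h(y_{uv})\Phi]=d^{-1/2}\,\E_{x_v}\bigl[\cS h(y_{uv})\ip{\Pi_vx_u}{\nabla_v\Phi}\bigr].
\end{equation}
For arbitrary $h$, if $b\perp x_u$ does not depend on $x_v$, then
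\begin{equation}\label{eq:ibpB}
\E_{x_v}[h(y_{uv})\ip b{x_v}\Phi]=\frac1{d-2}\,\E_{x_v}\bigl[h(y_{uv})\ip{b'}{\nabla_v\Phi}\bigr],
\end{equation}
where $b'=\omega(y_{uv})b-\ip b{x_v}\Pi_ux_v$ is orthogonal to $x_u$ and $x_v$.
\end{lemma}

\begin{proof}
Write $x_v=yx_u/\sqrt d+\sqrt{\omega(y)}\,\zeta$, where $\zeta$ is uniform on the unit sphere of $x_u^\perp$ and independent of $y=y_{uv}$. For fixed $\zeta$ we have $\partial x_v/\partial y=\Pi_vx_u/(\sqrt d\,\omega)$. Integrating by parts in $y$ gives \eqref{eq:ibpA}. For fixed $y$, the vector field $b-\ip b\zeta\zeta$ on $\Sph^{d-2}$ has divergence $-(d-2)\ip b\zeta$. The divergence theorem gives \eqref{eq:ibpB}.
\end{proof}

\section{Impossibility of distinguishing two geometries}\label{se:imp}

In this section $(d,q)$ is admissible and $f$ is a function on graphs with $|f|\le1$. We differentiate $\E f$ along a family of models that joins dimension $d$ to dimension $d+1$. The derivative is a sum over single edges, and a direct bound on it is too weak. Repeated integration by parts extends each edge to a path, which eventually closes into a cycle. The triangles produce a main term, and this is the same term for a change of $d$ and for a change of $q$. Everything else is $\tO(\nu^2)$.

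The intermediate models have connection functions that depend on the edge. Put
\[
I_+=\{y:p/4\le Q(y)\le p/2\},\qquad I_-=\{y:(1-p)/4\le1-Q(y)\le(1-p)/2\}.
\]

\begin{definition}
A family of smooth functions $K_e:[-\sqrt d,\sqrt d]\to[0,1]$ is \emph{regular} if, for each pair $e$,
\begin{enumerate}
\item $K_e-p$ has size $qp$, and $K_e'$ and $K_e''$ are tame;
\item $\E K_e\le2p$ and $\E(K_e-p)^2\le Cq^2p$;
\item $K_e\ge1/C$ on $I_+$ and $1-K_e\ge1/C$ on $I_-$.
\end{enumerate}
\end{definition}

By Lemma~\ref{le:size}, $K_e'$ and $K_e''$ then have size $qp$. In the next three subsections we fix a regular family. Given the points, the edges of $G$ are independent, with $\P(a_e=1)=K_e(y_e)$. We omit the argument $y_e$ of a function indexed by $e$.

Let $\Delta_ef(G)=f(G+e)-f(G-e)$. For a set of edges $H$, put $\Delta_H=\prod_{e\in H}\Delta_e$ and $F_H=\E[\Delta_Hf(G)\mid x_1,\dots,x_n]$. Then $F_H$ is multilinear in the values $K_e$ with $e\notin H$, and $\partial F_H/\partial K_e=F_{H+e}$. Hence, for $b\perp x_v$,
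\begin{equation}\label{eq:grad}
\ip b{\nabla_vF_H}=\sqrt d\sum_{u\ne v:\ vu\notin H}\ip b{x_u}K_{vu}'F_{H+vu}.
\end{equation}

\subsection{High frequencies are invisible}

\begin{lemma}\label{le:smooth}
For every $A$ there is an integer $L$ with the following property. Let $e=uv$, and let $r$ be orthogonal in $L^2(\rho)$ to all polynomials of degree at most $L$. Let $W_1$ be a function of $(x_w)_{w\ne u}$ and $(a_{vw})_{w\ne u}$. Let $W_2$ be a function of $(x_w)_{w\ne v}$ and $(a_{e'})_{e'\ne e}$. If $r$, $W_1$ and $W_2$ are bounded by $1$, then
\[
\E[r(y_e)W_1W_2]=O(d^{-A}).
\]
\end{lemma}

\begin{proof}
Let $\cF$ be generated by $(x_w,a_{vw})_{w\notin\{u,v\}}$, and let $\mu$ be the law of $x_v$ given $\cF$. Conditionally on $\cF$, the point $x_u$ is uniform, and $x_v$ is independent of $x_u$ and of the edges not incident to $v$. By the Cauchy--Schwarz inequality,
\[
\E[r(y_e)W_1W_2\mid\cF]^2\le\E_{x_u}\Bigl(\int r(\sqrt d\ip x{x_u})W_1(x)\,\mu(dx)\Bigr)^2
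\le\iint\sum_{j>L}r_j^2\,|P_j(\ip x{x'})|\,\mu(dx)\mu(dx').
\]
Here $r_j$ are the coefficients of $r$ in the orthonormal polynomials of $\rho$, so $\sum r_j^2\le1$. The $P_j$ are the Gegenbauer polynomials with $P_j(1)=1$, and we used the Funk--Hecke formula. Laplace's formula states that $P_j(s)=\E(s+\mathrm i\sqrt{1-s^2}\,\zeta_1)^j$ with $\zeta$ uniform on $\Sph^{d-2}$. (See \cite[Chapter~2]{AH} for both formulas.) The number in parentheses has squared modulus at most $\min\{1,s^2+\zeta_1^2\}$. Therefore
\[
|P_j(s)|\le C_L\bigl(|s|^L+d^{-L/2}\bigr)\qquad\text{for all }j>L.
\]
Let $x'$ be a second, conditionally independent sample from $\mu$. By \eqref{eq:range}, it suffices to show that $|\ip{x_v}{x'}|\le\ell^2\sqrt\nu$ outside an event of negligible probability.

Let $\Lambda(x)$ be the likelihood of $(a_{vw})_{w\ne u}$ when $x_v=x$, divided by its likelihood under independent Bernoulli$(p)$ variables. The density of $\mu$ with respect to the uniform law is $\Lambda/Z$, where $Z$ is the average of $\Lambda$ over the sphere. Since $Z$ is itself a likelihood ratio, $\P(Z\le e^{-\ell^2})\le e^{-\ell^2}$.

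We claim that $\E\Lambda(x_v)^{1/\ell}\le e^{CN}$. Given $x_v$, the factors of $\Lambda(x_v)$ are independent. If $p\ge c$, each factor has mean
\[
1+\frac{\E(K_{vw}-p)^2}{p(1-p)}\le1+Cq^2,
\]
and the claim follows from Jensen's inequality. Otherwise $q\ge c$. The power $1/\ell$ of a factor is then at most $p^{-1/\ell}\le C$ when $a_{vw}=1$, which has probability at most $2p$. It is at most $1/(1-p)$ when $a_{vw}=0$. So its mean is at most $1+Cp$, and the claim follows again.

By Markov's inequality, $\Lambda(x_v)/Z\le e^{C\ell^3N}$ except with probability $2e^{-\ell^2}$. The same is true of $x'$, which has the same conditional law. By \eqref{eq:rho},
\[
\P\bigl(|\ip{x_v}{x'}|>\ell^2\sqrt\nu\bigr)\le2e^{-\ell^2}+2e^{C\ell^3N-\ell^4N/2},
\]
which is negligible.
\end{proof}

\subsection{Square-root cancellation over subgraphs}

Let $H$ be a graph on $[k]$ with $m$ edges and no isolated vertex, where $k$ is bounded. A \emph{term of shape $H$ and weight $w$} is a sum
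\begin{equation}\label{eq:term}
\sum_\iota w_\iota\,\E\Bigl[P\prod_{e\in H}h_{\iota,e}(y_e)\,F_H\Bigr]
\end{equation}
over injections $\iota:[k]\to[n]$. Inside the expectation, vertices are identified with their images under $\iota$. The numbers $w_\iota$ are $\tO(w)$, and each $h_{\iota,e}$ has size $qp$. The factor $P$ is a polynomial in $(y_{ij})_{i<j\le k}$ with bounded degree and bounded coefficients.

\begin{lemma}\label{le:bessel}
The term \eqref{eq:term} is $\tO\bigl(w\,n^{k/2}(q^2p)^{m/2}\bigr)$. The logarithmic factor may be omitted if $P=1$, $|w_\iota|\le w$, and $\E[h_{\iota,e}\cdot(\lambda(y-t))^j]=O(qp)$ for each fixed $j$.
\end{lemma}

\begin{proof}
The idea is to replace each operation $h(y_e)\Delta_e$ by multiplication with a random variable that behaves like independent noise.

We may assume that $|w_\iota|\le1$ and that $P$ is a monomial. Absorbing powers of $y_e$ into $h_{\iota,e}$, we may also assume that $P$ involves no edge of $H$. Let $A$ be a large constant. Let $L$ be the integer of Lemma~\ref{le:smooth}, increased by the degree of $P$.

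\emph{Matching moments.} Consider one function $h=h_{\iota,e}$. Put $z=\lambda(y-t)$ and $s=\max_{j\le L}|\E[hz^j]|$. Then $s=\tO(qp)$, and $s=O(qp)$ under the additional hypothesis. Let $R_\pm$ be the function that is a polynomial of degree at most $L$ on $I_\pm$, vanishes elsewhere, and has the same moments as $h$ up to order $L$.

In the variable $z$, the set $I_+$ is an interval of length $\asymp1$ within distance $O(1)$ of the origin, and $z$ has density $\asymp p$ on it. The Gram matrix of $1,z,\dots,z^L$ on $I_+$ thus has eigenvalues $\asymp p$. Hence $\E R_+^2=O(s^2/p)$. In the variable $y$, the set $I_-$ is an interval of the same kind, with density $\asymp1$. Since $\E[hy^j]=O(\lambda^js)$, we get $\E R_-^2=O(\lambda^{2L}s^2)=O(s^2/p)$. Both functions are tame, with an exponent that does not depend on $L$. Define
\[
\eta_e=\frac{a_eR_+(y_e)}{K_e(y_e)}-\frac{(1-a_e)R_-(y_e)}{1-K_e(y_e)},\qquad Z_\iota=P\prod_{e\in H}\eta_e .
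\]
The denominators are at least $1/C$ wherever the numerators are nonzero.

\emph{Replacement.} We claim that $\E[Z_\iota f]$ differs from the expectation in \eqref{eq:term} by $O(d^{C-A})$. Replace the factors $\eta_e$ by $h(y_e)\Delta_e$ one at a time. At a given step the expression is $\E[\eta_eW\tilde f(G)]$. Here $\tilde f$ is an iterated difference of $f$, and $W$ is a product of tame factors, each depending only on $(y_{e'},a_{e'})$ for one pair $e'\ne e$. Averaging over $a_e$ gives
\[
\E[\eta_eW\tilde f]-\E[h(y_e)W\Delta_e\tilde f]
=\E[(R_+-h)(y_e)W\tilde f(G+e)]-\E[(R_--h)(y_e)W\tilde f(G-e)].
\]
Lemma~\ref{le:smooth} applies to both expectations on the right. Indeed, if $e=uv$, we put the factors of $W$ at $v$ into $W_1$ and everything else into $W_2$. This proves the claim.

\emph{Orthogonality.} Suppose that $\iota H\ne\iota'H$, and pick $e\in\iota H\setminus\iota'H$. After averaging over $a_e$, the pair $e$ enters $Z_\iota Z_{\iota'}$ only through $(R_+-R_-)(y_e)\,y_e^j$ for some $j\le\deg P$. Lemma~\ref{le:smooth} gives $\E[Z_\iota Z_{\iota'}]=O(d^{C-A})$.

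\emph{Conclusion.} The conditional mean of $\eta_e^2$ given the points is at most $C(R_+^2+R_-^2)$. By \eqref{eq:joint}, $\E Z_\iota^2=\tO((q^2p)^m)$, with no logarithm under the additional hypothesis. For each $\iota$, at most $k!$ injections $\iota'$ satisfy $\iota'H=\iota H$. If $A$ is large enough, we obtain
\[
\E\Bigl(\sum_\iota w_\iota Z_\iota\Bigr)^2=\tO\bigl(n^k(q^2p)^m\bigr),
\]
again with no logarithm under the additional hypothesis. The lemma follows from the replacement step and $|f|\le1$.
\end{proof}

Thus a term is $\tO(wN^{k/2})$ if $m\ge k$, and $\tO(wN^{k/2}\sqrt n)$ if $m=k-1$. By \eqref{eq:range}, there is a constant $k_0$ such that each of the following terms is $\tO(\nu^2)$:
\begin{enumerate}[label=(\roman*)]
\item a term with $m\ge k\ge4$ and weight $d^{-k/2}$;
\item a triangle of weight $d^{-2}$;
\item a path on $k_0$ vertices of weight $d^{-(k_0-1)/2}$.
\end{enumerate}
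We call these terms \emph{small}.

\subsection{Closing paths into cycles}

We write $F_{ijl}$ for $F_H$ when $H$ is the triangle on $i,j,l$. Sums over several vertices run over ordered tuples of distinct vertices.

\begin{lemma}\label{le:path}
Consider a term whose shape is the path $1,2,\dots,k$ with $2\le k<k_0$. Suppose that $P=1$, that the weight is $d^{-k/2}$, and that the functions on the last edge have mean zero. If $k\ge3$, the term is $\tO(\nu^2)$. If $k=2$, then
\[
\sum_{i,j}w_{ij}\E[h_{ij}F_{ij}]=d^{-1/2}\sum_{i,j,l}w_{ij}\,\E[(\cS h_{ij})K'_{jl}K'_{li}F_{ijl}]+\tO(\nu^2).
\]
\end{lemma}

\begin{proof}
Apply \eqref{eq:ibpA} at the leaf $k$, followed by \eqref{eq:grad}. With $b_k=\Pi_kx_{k-1}$, this replaces the last function $h$ by $\cS h$, and $F_H$ by
\[
\sum_u\ip{b_k}{x_u}K'_{ku}F_{H+ku}.
\]
Either $u\in\{1,\dots,k-2\}$, which closes a cycle, or $u$ is a new vertex, which we label $k+1$. In the second case $x_{k+1}$ appears outside $F$ only in $K'_{k,k+1}\ip{b_k}{x_{k+1}}$, and $b_k\perp x_k$. So \eqref{eq:ibpB} applies at the new leaf. Together with \eqref{eq:grad}, it produces a factor $\sqrt d/(d-2)$, a vector $b_{k+1}\perp x_{k+1}$, and the same two alternatives. We continue until the path has $k_0$ vertices.

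Each $\ip{b_j}{x_u}$ is a polynomial in the inner products with bounded degree and coefficients. So all the resulting expressions are terms. The final path has weight $d^{-(k_0-1)/2}$ and is small. Closing a cycle from vertex $j$ gives $j$ vertices, $j$ edges and weight $d^{-j/2}$, which is small for $j\ge4$.

It remains to consider $j=3$. If $k=3$, then
\[
\ip{b_3}{x_1}=d^{-1/2}\bigl(y_{12}-d^{-1/2}y_{13}y_{23}\bigr).
\]
The triangle therefore has weight $d^{-2}$ and is small. If $k=2$, then
\[
\ip{b_3}{x_1}=\omega(y_{12})\omega(y_{23})-d^{-1}\bigl(y_{13}-d^{-1/2}y_{12}y_{23}\bigr)^2 .
\]
Replacing this by $1$, and $\sqrt d/(d-2)$ by $d^{-1/2}$, changes the sum by small terms.
\end{proof}

\begin{lemma}\label{le:tri}
Consider a term whose shape is a triangle, with $P=1$ and weight $d^{-3/2}$. Suppose that the functions on the edge $12$ have mean zero, and that those on the edge $23$ have tame derivatives. Then the term is $\tO(\nu^2)$.
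\end{lemma}

\begin{proof}
Apply \eqref{eq:ibpA} with $u=1$, $v=2$ and $\Phi=h_{23}F_{123}$. Differentiating $h_{23}$ gives a triangle with the factor $h_{23}'\ip{\Pi_2x_1}{x_3}$. Differentiating $F_{123}$ gives a triangle with a pendant edge, with the factor $K'_{24}\ip{\Pi_2x_1}{x_4}$. In both cases the inner product is $d^{-1/2}$ times a polynomial in the $y_{ij}$ with bounded coefficients. Both terms thus have weight $d^{-2}$ and are small.
\end{proof}

\subsection{Interpolating between consecutive dimensions}

Let $g_1/\sqrt d,\dots,g_n/\sqrt d$ be independent copies of one coordinate of a uniform point on $\Sph^d$, independent of the $x_i$. The points $(\sqrt{\omega(g_i)}\,x_i,\,g_i/\sqrt d)$ are uniform on $\Sph^d$. Two of them have inner product at least $t_{p,d+1}$ exactly when $y_{ij}\ge T(g_i,g_j)$, where
\[
T(g,g')=\frac{\sqrt d\,t_{p,d+1}-gg'/\sqrt d}{\sqrt{\omega(g)\omega(g')}}.
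\]
Adding a dimension is thus the same as perturbing the thresholds at random. Put $\xi_0=Q(T)/p-1$. By rotation invariance, $\E\,\xi_0(g,g_2)=0$ for every $g$.

From now on we condition each $g_i$ to lie in $[-\ell,\ell]$, which changes probabilities negligibly. Under this law let
\[
\xi(g,g')=\xi_0(g,g')-\E\,\xi_0(g,g_2)-\E\,\xi_0(g_1,g')+\E\,\xi_0(g_1,g_2).
\]
Then $\xi-\xi_0$ is negligible on $[-\ell,\ell]^2$. Write $\partial$ for the derivative in the first argument. Both $\xi(g,g_2)$ and $\partial\xi(g,g_2)$ have mean exactly zero for every $g$. Since $T=t-gg'/\sqrt d+\tO(1/d)$ and $\partial T=-g'/\sqrt d+\tO(1/d)$, we have
\begin{equation}\label{eq:xi}
\xi(g,g')=\frac\gamma p\,\frac{gg'}{\sqrt d}+\tO(1/d),\qquad
\partial\xi(g,g')=\frac\gamma p\,\frac{g'}{\sqrt d}+\tO(1/d).
\end{equation}

Let $\varepsilon=d^{-B}$, where the constant $B$ is chosen so that $n^4\varepsilon\le d^{-3}$ and $\varepsilon\le p/d$. Let $\chi$ be a fixed smooth nondecreasing step function rescaled to width $\varepsilon$, so that $\chi=0$ on $(-\infty,-\varepsilon]$ and $\chi(s)+\chi(-s)=1$. For $\theta\in[0,1]$ and $e=ij$, define
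\[
\pi_e=p\bigl(1+\theta\xi(g_i,g_j)\bigr),\qquad \chi_e(y)=\chi(\pi_e-Q(y)),\qquad K_e=(1-q)p+q\chi_e .
\]
For every value of $(g_i)$ this is a regular family. The preceding lemmas therefore apply conditionally on $(g_i)$, with uniform constants. Let $\Psi(\theta,q)$ be the expectation of $f$ in this model, averaged over $(g_i)$. The models at $\theta=0$ and $\theta=1$ are within total variation distance $O(d^{-3})$ of $\cG(n,p,d,q)$ and $\cG(n,p,d+1,q)$, respectively.

Put $\delta_e=\chi'(\pi_e-Q(y))$ and $\dot\delta_e=\chi''(\pi_e-Q(y))$. Since $Q(y)$ is uniform on $[0,1]$, we have
\[
\E\chi_e=\pi_e,\qquad\E\delta_e=1,\qquad\E\dot\delta_e=0 .
\]
The function $\delta_e$ is nonnegative and is supported where $y=t+\tO(d^{-1/2})$. Consequently, pointwise in $y$,
\begin{equation}\label{eq:delta}
K_e'=q\rho\,\delta_e=\bigl(1+\tO(d^{-1/2})\bigr)q\gamma\,\delta_e,\qquad
\cS\dot\delta_e=-\frac{\delta_e}{\omega\rho}=-\bigl(1+\tO(d^{-1/2})\bigr)\frac{\delta_e}\gamma .
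\end{equation}
Moreover, $\E[\dot\delta_ey^j]=-j\,\E[\delta_ey^{j-1}/\rho]$. So both $qp\,\delta_e$ and $qp^2\dot\delta_e$ have size $qp$.

For a bounded function $w$ of $k$ variables, define
\[
\cE(H,w)=\sum_\iota\E\Bigl[w(g_1,\dots,g_k)\prod_{e\in H}(qp\,\delta_e)\,F_H\Bigr].
\]
Given $(g_i)$, this is a term of weight $\sup|w|$. Let $\cE_e(H,w)$ be the same sum with $qp\,\delta_e$ replaced by $qp^2\dot\delta_e$ on the single edge $e$. Writing $\triangle$ for the triangle, we set
\[
\Theta=\Theta(\theta,q)=\tfrac12(\gamma/p)^3d^{-3/2}\,\cE(\triangle,1).
\]

\begin{proposition}\label{pr:key}
Uniformly in $f$ and $\theta$,
\[
\Theta=O(\nu^{3/2}),\qquad
\partial_\theta\Psi=(\theta^2-\theta)\Theta+\tO(\nu^2),\qquad
\frac qd\,\partial_q\Psi=\Theta+\tO(\nu^2).
\]
\end{proposition}

\begin{proof}
On the support of $\delta_e$ we have $\lambda|y-t|\le1$. The second part of Lemma~\ref{le:bessel} gives $\cE(\triangle,1)=O((nq^2p)^{3/2})$. Since $\gamma/p\asymp\lambda$, this proves the first claim.

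\emph{Integration by parts in $g$.} Let $\tilde\rho$ be the density of $g_i$, which is within a factor $2$ of $\varphi$ on $[-\ell,\ell]$. For a bounded $w$ of mean zero, put $Jw(g)=\tilde\rho(g)^{-1}\int_g^\ell w\tilde\rho$. Then $\sup|Jw|\le C\sup|w|$, and $\E[w\Phi]=\E[Jw\cdot\Phi']$ for smooth $\Phi$. Let $\vartheta$ be the image of the identity function under $J$. Then $\vartheta=\tO(1)$ and $\E\vartheta(g_1)=\E g_1^2=1+O(1/d)$.

Suppose that $w$ has mean zero in the variable $g_v$, and let $J_v$ act on that variable. Differentiating $F_H$ and the factors $\delta_e$ with respect to $g_v$ gives
\begin{equation}\label{eq:ibpC}
\cE(H,w)=\theta\sum_{u:\ vu\notin H}\cE(H+vu,w_u)+\theta\sum_{u:\ vu\in H}\cE_{vu}(H,w_u),\qquad
w_u=J_vw\cdot\partial\xi(g_v,g_u).
\end{equation}
Here $u$ ranges over $[k+1]\setminus\{v\}$, and $u=k+1$ stands for a new vertex. By \eqref{eq:xi}, this step multiplies the weight by $\tO(d^{-1/2})$.

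As a first consequence, if $w=\tO(d^{-3/2})$ is a function of three variables, then
\begin{equation}\label{eq:mean}
\cE(\triangle,w)=(\E w)\,\cE(\triangle,1)+\tO(\nu^2).
\end{equation}
Indeed, $w-\E w$ is a sum of three martingale differences, each of mean zero in one variable. Applying \eqref{eq:ibpC} to these produces only small terms.

\emph{The derivative in $\theta$.} We have $2\partial_\theta\Psi=\cE(\{12\},\xi)$. Apply \eqref{eq:ibpC} at vertex $2$, then at the new leaf, and so on. On the path with $k$ vertices the weight is $d^{-(k-1)/2}$. The function $w$ has mean zero in $g_k$, because $\partial\xi(g_{k-1},g_k)$ does. Each step yields three kinds of terms:
\begin{itemize}
\item the next path, which is small once it has $k_0$ vertices;
\item graphs with $k$ vertices, $k$ edges and weight $d^{-k/2}$, which are small for $k\ge4$;
\item the same path with weight $d^{-k/2}$ and $qp^2\dot\delta$ on its last edge, which is $\tO(\nu^2)$ for $k\ge3$ by Lemma~\ref{le:path}.
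\end{itemize}
Only two contributions remain:
\[
2\partial_\theta\Psi=\theta^2\,\cE(\triangle,w')+\theta\,\cE_{12}(\{12\},w'')+\tO(\nu^2).
\]
By \eqref{eq:xi},
\begin{align*}
w'&=J_3\bigl[J_2\xi(g_1,g_2)\,\partial\xi(g_2,g_3)\bigr]\,\partial\xi(g_3,g_1)
=(\gamma/p)^3d^{-3/2}g_1^2\,\vartheta(g_2)\vartheta(g_3)+\tO(d^{-2}),\\
w''&=J_2\xi(g_1,g_2)\,\partial\xi(g_2,g_1)=(\gamma/p)^2d^{-1}g_1^2\,\vartheta(g_2)+\tO(d^{-3/2}).
\end{align*}
Lemma~\ref{le:path} with $k=2$, together with \eqref{eq:delta}, gives
\[
\cE_{12}(\{12\},w'')=-(\gamma/p)\,d^{-1/2}\,\cE(\triangle,w'')+\tO(\nu^2).
\]
By \eqref{eq:mean}, the two contributions equal $2\theta^2\Theta$ and $-2\theta\Theta$ up to $\tO(\nu^2)$. This proves the second claim.

\emph{The derivative in $q$.} Put $h_e=\chi_e-p-(\pi_e-p)\delta_e$. This function has mean zero and size $p$. Since $\partial_qK_e=\chi_e-p$,
\[
\frac qd\,\partial_q\Psi=\frac1{2d}\sum_{i,j}\E[q\,h_{ij}F_{ij}]+\frac\theta d\,\partial_\theta\Psi .
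\]
The last summand is $\tO(\nu^2)$ by the first two claims. By Lemma~\ref{le:path}, the first summand equals
\[
\tfrac12d^{-3/2}\sum_{i,j,l}\E[q\,(\cS h_{ij})K'_{jl}K'_{li}F_{ijl}]+\tO(\nu^2).
\]
Given $(g_i)$, Lemma~\ref{le:size} and \eqref{eq:rho} show that
\[
\E\,\cS h_e=\E[h_ey]+\tO(p/d)=\gamma\bigl(1+\tO(d^{-1/2})\bigr).
\]
The function $\cS h_e-(\E\,\cS h_e)\delta_e$ has mean zero and size $p$. So Lemma~\ref{le:tri} allows us to replace $\cS h_{ij}$ by $(\E\,\cS h_{ij})\delta_{ij}$. By \eqref{eq:delta}, the result is $\Theta+\tO(\nu^2)$.
\end{proof}

\subsection{Concluding the proof}

Write $\cG_{d,q}$ for $\cG(n,p,d,q)$. Some intermediate pairs below are admissible only with $c/4$ in place of $c$, which affects only the constants. Proposition~\ref{pr:key} yields three bounds:
\begin{align}
\TV(\cG_{d,q},\cG_{d+1,q})&=O(\nu^{3/2}),\label{eq:S1}\\
\TV(\cG_{d,q},\cG_{d,q'})&=O\bigl(|\sigma_3(d,q)-\sigma_3(d,q')|\bigr),\label{eq:S2}\\
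\TV(\cG_{d,q},\cG_{d+1,q_+})&=\tO(\nu^2),\qquad\text{if } q_+=q(1+1/d)^{1/6}\le1 .\label{eq:S3}
\end{align}

For \eqref{eq:S1}, integrate $\partial_\theta\Psi$ over $[0,1]$ and take the supremum over $f$.

For \eqref{eq:S2}, note that $\partial_q\Psi(0,q)=O(d\nu^{3/2}/q)=O(\partial_q\sigma_3)$. The derivative in $q$ of $\E f$ under $\cG_{d,q}$ differs from $\partial_q\Psi(0,q)$ by $O(n^4\varepsilon)=O(d^{-3})$. This is because the connection probabilities of the two models agree outside an event of probability $O(n^2\varepsilon)$.

For \eqref{eq:S3}, let $q(\theta)=q(1+1/d)^{\theta^2/2-\theta^3/3}$, which increases from $q$ to $q_+$. Its logarithmic derivative is $(\theta-\theta^2)(1+O(1/d))/d$. The two main terms in Proposition~\ref{pr:key} therefore cancel, and $\frac{\mathrm d}{\mathrm d\theta}\Psi(\theta,q(\theta))=\tO(\nu^2)$.

\begin{proof}[Proof of Theorem~\ref{th:main}(a)]
We distinguish three cases.

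\emph{Case 1: $q'\le q$.} First lower $q$ to $q'$ using \eqref{eq:S2}. Then raise the dimension one step at a time using \eqref{eq:S1}. Each move costs at most a constant times the decrease in $\sigma_3$. The total is $O(\sigma_3-\sigma_3')$.

In the other two cases we use steps of type \eqref{eq:S3}. These keep $\sigma_3$ fixed. Since $\sigma_4=\sigma_3^{4/3}d^{-1/3}$, such a step lowers $\sigma_4$ by an amount of order $\nu^2$. A sequence of them thus costs at most $(\log d')^C$ times the decrease in $\sigma_4$.

\emph{Case 2: $q'>q$ and $\sigma_3'\ge\sigma_3$.} Move through the pairs $(j,q(j/d)^{1/6})$ for $j=d,\dots,d'$. They are admissible, and their second entries are at most $q'$. At the last pair $\sigma_4$ has the value $\sigma_4''=\sigma_3^{4/3}(d')^{-1/3}$. Now raise the geometry strength to $q'$ using \eqref{eq:S2}. The total cost is at most
\[
(\log d')^C(\sigma_4-\sigma_4'')+C(\sigma_3'-\sigma_3).
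\]
With $N'$ belonging to $q'$, we have $0\le\sigma_4'-\sigma_4''\le2\sqrt{N'/d'}\,(\sigma_3'-\sigma_3)$. Also $(\log d')^C\sqrt{N'/d'}=O(1)$ by \eqref{eq:range}. The bound follows.

\emph{Case 3: $q'>q$ and $\sigma_3'<\sigma_3$.} Let $q_j=q'(j/d')^{1/6}$, so that $q_d<q<q_{d'}$. Let $d_1$ be the largest $j$ with $q_j\le q$. For $d_1\le j\le d'$ we have $q_j\ge q/2$, and the value of $\nu$ at $(j,q_j)$ is $(\sigma_3'/j)^{2/3}\le N/d$. So these pairs are admissible. By Case 1, moving from $(d,q)$ to $(d_1,q_{d_1})$ costs $O(\sigma_3-\sigma_3')$, and it does not increase $\sigma_4$. Moving on through the pairs $(j,q_j)$ to $(d',q')$ costs at most $(\log d')^C(\sigma_4-\sigma_4')$.
\end{proof}

\section{Estimating the dimension using signed cycles}\label{se:pos}

We now show that $\tau_3$ and $\kappa_4$ attain the bounds of the previous section. The two lemmas below do not need admissibility. They assume only that $p\le1-c$ and $n,1/p,1/q\le d^C$.

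\subsection{Estimating the expectation}

Let $\bar s(y)=\ind{y\ge\sqrt d\,t_{p,d}}-p$. Let $\mu_k(d)$ be the expectation of $\prod_e\bar s(y_e)$ over a cycle of length $k$. Since the conditional mean of $a_e-p$ is $q\bar s(y_e)$,
\[
\E\tau_3=\binom n3q^3\mu_3(d),\qquad\E\kappa_4=3\binom n4q^4\mu_4(d).
\]
Let $c_j(y_{12})$ be the expectation of $\prod_e\bar s(y_e)$ over a path with $j$ edges from $1$ to $2$, given $x_1$ and $x_2$. We have $\E\bar s=0$, $\E|\bar s|\le2p$, and $\E[\bar sy]=\gamma(1+\tO(1/d))$. For $|y|\le\ell$ it follows that
\begin{equation}\label{eq:c2}
c_2(y)=\frac{\gamma^2y}{\sqrt d}+\tO(p^2/d),\qquad c_3(y)=\tO(p^3/d).
\end{equation}
The first estimate comes from \eqref{eq:joint}. The second comes from the first and the identity $\E[y_{13}\bar s(y_{32})\mid x_1,x_2]=y_{12}\E[\bar sy]/\sqrt d$.

\begin{lemma}\label{le:mean}
For $k\in\{3,4\}$ we have $\mu_k(d)=\gamma^kd^{1-k/2}(1+\epsilon_k(d))$, where
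\[
\epsilon_k(d)=\tO(d^{-1/2}),\qquad\epsilon_k(d+1)-\epsilon_k(d)=\tO(d^{-3/2}).
\]
\end{lemma}

\begin{proof}
The first bound follows from \eqref{eq:c2}, since $\mu_3=\E[\bar sc_2]$ and $\mu_4=\E c_2^2$.

For the second bound we treat the dimension as a real parameter. For $0\le s\le d^{-1/2}$, let $\P_s$ be the law on the box with density proportional to $\det(I+sY)^{(s^{-2}-k-1)/2}$. The power series of the logarithm shows that this density is proportional to
\[
\exp\Bigl(-\tfrac12\sum_{i<j}y_{ij}^2+sV(s,Y)\Bigr),\qquad V(0,Y)=\tfrac16\Tr Y^3,
\]
and that every partial derivative of $V$ of fixed order is $\tO(1)$. Define $t(s)$ by $\P_s(y_{12}\ge t(s))=p$. Let $\tilde\mu(s)$ be the $\P_s$-expectation of $\prod_e(\ind{y_e\ge t(s)}-p)$ over the cycle. For $D\in\{d,d+1\}$, the difference $\tilde\mu(D^{-1/2})-\mu_k(D)$ is negligible.

For $t'$ within $1/\ell$ of $t$, all derivatives of $\P_s(y_{12}\ge t')$ in $(s,t')$ are $\tO(p)$. The first derivative in $t'$ has absolute value $\asymp\gamma$. Hence all derivatives of $t(s)$ are $\tO(1)$. It follows that all derivatives of $\tilde\mu$ are $\tO(p^k)$. Indeed, each edge of the cycle contributes either an integral against $|\ind{y_e\ge t(s)}-p|\varphi$ or a boundary value, and both are $\tO(p)$.

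Under $\P_0$ the entries are independent, so $\tilde\mu(0)=0$. For $k=4$ we also have $\tilde\mu'(0)=0$. This is because every monomial of $\Tr Y^3$, and every boundary value, leaves some centered factor of the cycle untouched. By Taylor's formula, $\tilde\mu(s)/s^{k-2}$ has derivative $\tO(p^k)$. Its values at $d^{-1/2}$ and $(d+1)^{-1/2}$ therefore differ by $\tO(p^kd^{-3/2})$.
\end{proof}

\subsection{Estimating the variance}

\begin{lemma}\label{le:var}
We have $\Var\tau_3\le C(np)^3(1+\tO(\nu))$ and $\Var\kappa_4\le C(np)^4(1+\tO(\nu+\nu^2))$.
\end{lemma}

\begin{proof}
By \eqref{eq:joint}, a bounded product of factors $|a_e-p|$ involving $m$ distinct edges has expectation $O(p^m)$. Pairs of cycles on the same vertex set thus contribute $O((np)^3)$ and $O((np)^4)$, respectively. By rotation invariance, signed cycles with at most one common vertex are independent. For the remaining pairs we integrate out the vertices that are not shared and use \eqref{eq:c2}.

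Two triangles with a common edge have covariance at most $\E[(a_{12}-p)^2q^4c_2^2]=\tO(q^4p^5/d)$. There are $O(n^4)$ such pairs, and they contribute $(np)^3\tO(\nu)$.

For two quadrilaterals with three common vertices, each private vertex gives a factor $q^2c_2$, and at least two distinct edges remain. The covariance is at most $\tO(q^4p^6/d)$. The $O(n^5)$ such pairs contribute $(np)^4\tO(\nu)$.

Two quadrilaterals that share only the vertices $1$ and $2$ are independent given $(x_1,x_2,a_{12})$. Each has conditional mean $(a_{12}-p)q^3c_3$ or $q^4c_2^2$. Both of these have second moment $\tO(q^6p^7/d^2)$. The $O(n^6)$ such pairs contribute $(np)^4\tO(\nu^2)$.
\end{proof}

\subsection{Concluding the proofs}

\begin{proof}[Proof of Theorem~\ref{th:main}(b)]
Let $\Gamma=|\sigma_3-\sigma_3'|+|\sigma_4-\sigma_4'|$. We may assume that $\Gamma\ge1$. The statistics $\tau_3/(np)^{3/2}$ and $\kappa_4/(np)^2$ have variance $O(1)$ in both models. Their means are $\sigma_k(1+\epsilon_k(d))$ for $k=3,4$, up to factors $\asymp1$ that depend only on $n$ and $p$. By Chebyshev's inequality, it suffices to show that
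\[
\min\{\sigma_k,\sigma_k'\}\,|\epsilon_k(d)-\epsilon_k(d')|=o(\Gamma)\qquad\text{for }k=3,4,
\]
since one of the two statistics then has means that differ by at least $\Gamma/C$.

Lemma~\ref{le:mean} gives $\epsilon_k(d)-\epsilon_k(d')=\tO(d^{-1/2}(1-d/d'))$. Put
\[
\sigma=\min\{\sigma_3,\sigma_3'\},\qquad M=\sigma^{4/3}d^{-1/3}(1-d/d').
\]
The numbers $\sigma^{4/3}d^{-1/3}$ and $\sigma^{4/3}(d')^{-1/3}$ are within $|\sigma_3-\sigma_3'|$ of $\sigma_4$ and $\sigma_4'$, respectively. Hence
\[
M\le3\sigma^{4/3}\bigl(d^{-1/3}-(d')^{-1/3}\bigr)\le6\Gamma .
\]
For $k=4$, we have $\min\{\sigma_4,\sigma_4'\}\le\sigma^{4/3}d^{-1/3}$, so the quantity to be bounded is $\tO(d^{-1/2}M)$. For $k=3$, we have $\sigma\le1+\sigma^{4/3}$, so it is $\tO(d^{-1/2}+d^{-1/6}M)$. Both are $o(\Gamma)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:est}]
Let $\hat\tau=\tau_3/\binom n3$ and $\hat\kappa=\kappa_4/(3\binom n4)$. By Lemmas~\ref{le:mean} and~\ref{le:var}, these estimate $q^3\mu_3(d)$ and $q^4\mu_4(d)$ with relative errors $O_\P(r_3)$ and $O_\P(r_4)$, where
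\[
r_3=\frac{\sqrt d}{N^{3/2}}+\tO(1/N),\qquad r_4=\frac d{N^2}+\tO(1/N).
\]
By Lemma~\ref{le:mean}, both $-\log\mu_3(D)$ and $\log(\mu_3(D)^4/\mu_4(D)^3)$ have positive increments $\asymp1/D$ on the integers $D\ge n^c$.

For (a), let $\hat d\ge n^c$ make $\log\mu_3(\hat d)$ closest to $\log(\hat\tau/q^3)$. Then $\log(\hat d/d)=O_\P(r_3)$. For (b), let $\hat d\ge n^c$ make $\log(\mu_3(\hat d)^4/\mu_4(\hat d)^3)$ closest to $\log(\hat\tau^4/\hat\kappa^3)$. The powers of $q$ cancel, and $\log(\hat d/d)=O_\P(r_3+r_4)$. Since $\sqrt d/N^{3/2}\le d/N^2+1/N$, both claims follow.

For (c), let $r\ge1$ be the asserted lower bound, and put $d'=d-\lceil2r\rceil$. By Theorem~\ref{th:main}(a), the distance between $\cG_{d,q}$ and $\cG_{d',q}$ is $O(r\nu^{3/2})$. The distance between $\cG_{d,q}$ and $\cG_{d',q(d'/d)^{1/6}}$ is $\tO(r\nu^2)$. With the constant $C$ in $r$ large enough, the relevant distance is at most $1/3$. An estimator then has error at least $r$ with probability at least $1/3$ under one of the two models.
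\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:noise}]
Let $\sigma_3',\sigma_4'$ belong to $(D,1)$. Since $\sigma_4=\sigma_3^2/N$, we have $\sigma_4'/\sigma_4=q^2(\sigma_3'/\sigma_3)^2$.

For $D=\lceil d/q^6\rceil$ the pair $(D,1)$ is admissible and $\log D=O(\ell)$. Moreover, $0\le\sigma_3-\sigma_3'\le\sigma_3/d=O(\sigma_4)$ and $\sigma_4'\le\sigma_4$. So (a) follows from Theorem~\ref{th:main}(a).

For (b), if $\sigma_3'\le(1+c/2)\sigma_3$, then $\sigma_4'\le(1-c/2)\sigma_4$. Otherwise $\sigma_3'-\sigma_3\ge c\sigma_3/2\ge c\sigma_4/2$. In either case Theorem~\ref{th:main}(b) gives the claim.
\end{proof}

For $\beta<1/2$, Corollary~\ref{co:diag} follows from the three theorems and \eqref{eq:detect}, with $c$ small enough. For $\beta\ge1/2$ only part (IV) applies. In that case choose $\beta'<1/2$ with $\alpha+6\beta'>3$. Resampling edges independently turns the model with $\beta'$ into the model with $\beta$, and it preserves $\cG(n,p)$. It therefore cannot increase the distance.

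\section{Other connection functions}\label{se:gen}

The form of the noise plays no role in Theorem~\ref{th:noise}(a) for dense graphs. Let $p\in[c,1-c]$ and $u=\ip{x_1}{x_2}$. Let $\phi:[-1,1]\to[0,1]$ be nondecreasing with $\E\phi(u)=p$. It may depend on $n$ and $d$, and it need not be continuous. Denote the corresponding graph by $\cG_\phi$, and define the \emph{strength} of $\phi$ by
\[
q=\frac{\E[u\,\phi(u)]}{\E[u\ind{u\ge t_{p,d}}]}.
\]
Monotonicity gives $q\ge0$. The inequality $(u-t_{p,d})(\ind{u\ge t_{p,d}}-\phi(u))\ge0$ gives $q\le1$. The strength of $\phi_q$ is $q$.

\begin{theorem}[Other connection functions]\label{th:gen}
Suppose that $\phi$ has strength $q$, that $\Var\phi(u)\le q^2/c$, and that $(d,q)$ is admissible. Then $\cG_\phi$ is within total variation distance $(\log d)^CN^2/d$ of both $\cG(n,p,d,q)$ and $\cG(n,p,\lceil d/q^6\rceil)$.
\end{theorem}

The variance condition holds automatically, for small enough $c$, if the strength is bounded away from zero.

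\begin{proof}
By Theorem~\ref{th:noise}(a), it suffices to compare $\cG_\phi$ with $\cG(n,p,d,q)$. Regard $\phi_q$ and $\phi$ as functions of $y=\sqrt d\,u$, and extend them by constants. Convolve them with a smooth probability density of width $\varepsilon$, with $\varepsilon$ as in Section~\ref{se:imp}, to obtain $K^0$ and $K^1$. By monotonicity, each function changes by $O(\varepsilon)$ in $L^1(dy)$. Each graph law thus changes by $O(n^2\varepsilon)$.

The functions $K=(1-\theta)K^0+\theta K^1$ form a regular family. Conditions (a) and (b) follow from the variance assumption. Condition (c) follows from monotonicity: we have $\E K\le K(y)+Q(y)$ for every $y$, and similarly for $1-K$.

Let $h=K^1-K^0-\E(K^1-K^0)$. It has mean zero and size $qp$. Since $\phi$ and $\phi_q$ have the same strength, $\E[hy]=O(\varepsilon)$. Lemma~\ref{le:path} gives
\[
\frac1d\,\partial_\theta\E f=\frac1{2d}\sum_{i,j}\E[h(y_{ij})F_{ij}]+O(n^2\varepsilon)
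=\tfrac12d^{-3/2}\sum_{i,j,l}\E[\cS h(y_{ij})K'_{jl}K'_{li}F_{ijl}]+\tO(\nu^2).
\]
By Lemma~\ref{le:size}, $\E\,\cS h=\tO(qp/d)$, so the constant part of $\cS h$ gives a small term. The centered part contributes $\tO(\nu^2)$ by Lemma~\ref{le:tri}. Therefore $\partial_\theta\E f=\tO(d\nu^2)=\tO(N^2/d)$. Integrating over $\theta$ completes the proof.
\end{proof}

\end{document}
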